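\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}

\title{Sharp $L^\infty$ bounds for spectral projectors at every bandwidth: twist spheres and tori of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P_{\lambda,\delta}$ be the spectral projector of $\sqrt{-\Delta}$ on $[\lambda-\delta,\lambda+\delta]$. On every sphere or torus of revolution satisfying the twist condition, and for every $0\leq\delta\leq 1$, we bound its $L^2\to L^\infty$ norm away from the poles by $\lambda^{\eps}(\lambda^{1/2}\delta^{1/2}+\lambda^{3/8}\delta^{1/8}+\lambda^{1/4})$. Elliptic and hyperbolic closed geodesics are allowed. The exponents are optimal at every bandwidth when the rotation number of the equator is rational or Liouville. In particular all eigenfunctions are $O(\lambda^{1/4+\eps})$ away from the poles, and the exponent $1/4$ is optimal on each of these surfaces. The upper bound also holds inside the Euclidean disk, away from its center. The main step is an estimate for lattice points in very thin neighborhoods of a convex curve, proved by a determinant method near osculating parabolas.
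\end{abstract}

\section{Introduction}

Consider a compact Riemannian surface $(M,g)$ and an orthonormal basis $(\phi_j)$ of $L^2(M)$ with $-\Delta\phi_j=\lambda_j^2\phi_j$. Dirichlet conditions are imposed if there is a boundary.

\begin{definition}
For $\lambda\geq 2$ and $0\leq\delta\leq 1$, we write $P_{\lambda,\delta}:=1_{[\lambda-\delta,\lambda+\delta]}(\sqrt{-\Delta})$.
\end{definition}

For a compact set $K\subset M$,
\begin{equation}\label{diag}
\|P_{\lambda,\delta}\|^2_{L^2(M)\to L^\infty(K)}=\sup_{x\in K}\sum_{|\lambda_j-\lambda|\leq\delta}|\phi_j(x)|^2 .
\end{equation}
For $\delta=1$ this quantity is $O(\lambda)$ on any closed surface \cite{Hor}. For $\delta=0$ it measures the largest value of a normalized eigenfunction. The problem is to describe the transition between these two cases, see \cite{Ger}. Bourgain \cite{Bou} predicted polynomial gains for integrable geodesic flows. On surfaces of revolution, such gains have been obtained from intervals of width at least $\lambda^{-1/3}$ \cite{Cha25,CCdV}. In this article we find the optimal exponents for all $\delta$.

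\subsection{Results for the model cases}

All our metrics have the form $g=ds^2+a(s)^2d\theta^2$, with $\theta\in\R/2\pi\Z$. We put $A:=\max a$ and introduce the action
\begin{equation}\label{action}
h(\mu):=\frac1\pi\int_{\{a\geq\mu\}}\sqrt{1-\frac{\mu^2}{a(s)^2}}\,ds,\qquad 0\leq\mu\leq A .
\end{equation}

\begin{definition}\label{def:twist}
A {\rm twist sphere} is a smooth sphere of revolution such that the only critical point of $a$ is a nondegenerate maximum, and such that $h''$ does not vanish on $[0,A]$.

A {\rm twist torus} is a smooth torus of revolution such that $a$ has exactly two critical points, both nondegenerate, and such that $h''$ does not vanish on $(A_0,A]$, where $A_0:=\min a$.

In both cases the {\rm equator} is the parallel $s=s_0$ on which $a=A$. Its {\rm rotation number} is $\omega:=(A|a''(s_0)|)^{-1/2}$.
\end{definition}

The function $h$ is smooth on the indicated intervals, and the condition on $h''$ is the usual nondegeneracy condition for the geodesic flow, compare \cite{Ble}. Every ellipsoid of revolution which is not round is a twist sphere (Appendix \ref{app:ex}). On a twist torus, the shortest parallel is a hyperbolic closed geodesic.

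\begin{theorem}\label{main}\footnote{We write $X\lesssim Y$ for $X\leq CY$, where $C$ may depend on the surface, on $K$, on $\eps$ and on the constants declared fixed, but never on $\lambda$ or $\delta$. We write $X\simeq Y$ if $X\lesssim Y\lesssim X$.}
Let $M$ be a twist sphere and $K\subset M$ a compact set containing no pole, or let $M$ be a twist torus and $K\subset M$ any compact set. Let $\eps>0$. For all $\lambda\geq2$ and $0\leq\delta\leq1$,
\begin{equation}\label{upper}
\|P_{\lambda,\delta}\|_{L^2(M)\to L^\infty(K)}\lesssim\lambda^{\eps}\left(\lambda^{\frac12}\delta^{\frac12}+\lambda^{\frac38}\delta^{\frac18}+\lambda^{\frac14}\right).
\end{equation}
In particular, every solution of $-\Delta\phi=\lambda^2\phi$ satisfies
\[\|\phi\|_{L^\infty(K)}\lesssim\lambda^{\frac14+\eps}\|\phi\|_{L^2(M)}.\]
\end{theorem}

The three terms dominate for $\delta\geq\lambda^{-1/3}$, for $\lambda^{-1}\leq\delta\leq\lambda^{-1/3}$ and for $\delta\leq\lambda^{-1}$ respectively. None of them can be improved.

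\begin{theorem}\label{sharp}
In the setting of Theorem \ref{main}, assume that the interior of $K$ meets the equator. Let $\kappa\geq0$. If $\omega$ is a rational number or a Liouville number, then
\begin{equation}\label{exponent}
\limsup_{\lambda\to\infty}\frac{\log\|P_{\lambda,\lambda^{-\kappa}}\|_{L^2(M)\to L^\infty(K)}}{\log\lambda}=\max\left(\frac{1-\kappa}2,\ \frac{3-\kappa}8,\ \frac14\right).
\end{equation}
For arbitrary $\omega$, this equality holds when $\kappa\notin(1/3,1)$, and there is a sequence of normalized eigenfunctions with $\|\phi\|_{L^\infty(K)}\gtrsim\lambda^{1/4}$.
\end{theorem}

The Liouville numbers form a residual set, and $\omega$ is a continuous and open function of the profile $a$. So the hypothesis on $\omega$ is generic in the sense of Baire. For an ellipsoid, $\omega$ is the ratio of the axes.

\begin{theorem}\label{disk}
The bound \eqref{upper} holds on the Euclidean unit disk $\D$, for every compact set $K$ which avoids the center and the boundary.
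\end{theorem}

We do not claim that \eqref{upper} is optimal on the disk, or when $K$ avoids the equator, or in the middle range when $\omega$ is Diophantine.

\subsection{Quantum integrability and lattice points}

The operators $\sqrt{-\Delta}$ and $\frac1i\partial_\theta$ commute. By the Bohr--Sommerfeld rules, their joint eigenvalues in our interval correspond to lattice points near the graph of $x\mapsto\lambda h(x/\lambda)$. We count these points with the next theorem.

\begin{theorem}\label{lattice}
Fix $C_0\geq1$ and $\eps>0$. Let $\lambda\geq2$, let $I$ be a compact interval of length $L$, and let $f\in C^4(I)$ satisfy
\begin{equation}\label{hyp}
C_0^{-1}\leq\lambda|f''|\leq C_0,\qquad\lambda^2|f'''|\leq C_0,\qquad\lambda^3|f^{(4)}|\leq C_0 .
\end{equation}
For $\lambda^{-1}\leq\delta\leq\lambda^{-1/3}$,
\[
\#\{(x,y)\in\Z^2:\ x\in I,\ |y-f(x)|\leq\delta\}\lesssim\lambda^\eps\left(L\,(\delta/\lambda)^{\frac14}+(\lambda\delta)^{\frac12}\right).
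\]
\end{theorem}

For $L\simeq\lambda$ the bound is $\lambda^{3/4+\eps}\delta^{1/4}$. Up to $\lambda^\eps$, it decreases from $\lambda^{2/3}$ to $\lambda^{1/2}$ as $\delta$ goes from $\lambda^{-1/3}$ to $\lambda^{-1}$.

\subsection{Earlier results}

H\"ormander's bound $\lambda^{1/2}$ for eigenfunctions is attained at the poles of any sphere of revolution, see \cite{SZ}. This is why they are excluded. Some condition like the twist is also necessary, as the round sphere shows.

For an open set of symmetric spheres of revolution, Chabert \cite{Cha25} proved the bound $(\lambda\delta)^{1/2}$ away from the poles for $\delta\geq\lambda^{-1/32}$. This gives $\lambda^{1/2-1/64}$ for eigenfunctions. Our starting point is the paper \cite{CCdV} of Chabert and Colin de Verdi\`ere. They assume a Weyl remainder $O(\lambda^{2/3})$ in place of the twist condition, and obtain the bound $\lambda^{5/12}$ for $\delta=\lambda^{-1/3}$, away from the poles and the equator. They obtain the same bound inside the disk, and $\lambda^{4/9}$ up to its boundary. They conjecture that the right size at this bandwidth is $\lambda^{1/3}$ on spheres. Hyperbolic closed geodesics are excluded from their setting. Bounds in $L^4$ for $\delta\geq\lambda^{-1/3+\eps}$ are proved in \cite{Cha26}, where the lattice point problem is identified as the main obstacle to thinner intervals.

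For \emph{joint} eigenfunctions of quantum integrable surfaces, Galkowski and Toth \cite{GT} proved the bound $\lambda^{1/4}$ under a Morse condition. An arbitrary eigenfunction is a sum of joint eigenfunctions, so their result does not apply to it without information on multiplicities.

Estimates of the lattice point discrepancy give $O(\lambda\delta+\lambda^{131/208+\eps})$ points within distance $\delta$ of a smooth convex curve of size $\lambda$ \cite{Hux03}; see \cite{CGZZ} for recent progress on the circle. Such bounds no longer improve once $\delta$ is slightly smaller than $\lambda^{-1/3}$. For points lying exactly on the curve, Swinnerton-Dyer \cite{SD} obtained $\lambda^{3/5+\eps}$ in class $C^3$, and Bombieri and Pila \cite{BP} obtained $\lambda^{1/2+\eps}$ in class $C^\infty$. Determinants are applied to points on $C^4$ graphs in the recent preprint \cite{C4}. Points near a curve are studied in \cite{Hux89,BS,Tri}, and by the Bombieri--Pila method, for sufficiently small $\delta$, in \cite{Hux07}.

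\subsection{Ideas of the proof}

As in \cite{CCdV}, we compute \eqref{diag} in the joint eigenbasis and weight each term by its distance to the caustic. We need three ingredients.

\begin{enumerate}
\item A joint eigenfunction of frequency $\lambda$ and angular momentum $n\geq0$ satisfies $|\phi|^2\lesssim\lambda^{1/2}(1+|n-\lambda a(s)|)^{-1/2}$, also near the critical parallels. So it is enough to show that an interval of length $L$ contains at most about $(\lambda\delta)^{1/4}L^{1/2}$ of the relevant integers $n$.
\item The Bohr--Sommerfeld rule holds with an error $O(1/\lambda)$. Near a hyperbolic geodesic the error is larger, but so is the curvature of the action curve, in the same proportion.
\item An arc of length $\lambda^{1/2}$ of the action curve stays within $O(1/\lambda)$ of a parabola. On a piece of length slightly less than $(\lambda/\delta)^{1/4}$, some irreducible integer polynomial is smaller than $1$ on the whole strip, so it vanishes at all its lattice points. We enlarge the piece until the polynomial stops being small. At that scale, its zero set can only carry a number of lattice points proportional to the length of the piece.
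\end{enumerate}

The third step builds on the determinant method of \cite{BP}. Coordinates adapted to a thin neighborhood of a variety are used in this way by Heath-Brown \cite{HB}. The principle that a curve with a large equation has few integer points appears in \cite{EV,Wal}. Straight lines are exceptional, and we treat them by the classical analysis of major arcs \cite{Hux89,BS}.

\section{Lattice points near a convex curve}

We may assume that $\lambda$ is large and that $f''>0$. Let $T:=\{(x,y):x\in I,\ |y-f(x)|\leq\delta\}$.

\subsection{Points on straight segments}

A point $P\in T\cap\Z^2$ is called \emph{aligned} if the segment $[P,P+(q,p)]$ lies in $T$ for some coprime integers $q\geq1$ and $p$. By convexity, a nonvertical line meets $T$ in at most two segments. In each of them, all lattice points except the last one are aligned. A vertical line contains at most one lattice point of $T$. Hence \emph{no three nonaligned points are collinear}.

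\begin{lemma}\label{aligned}
The number of aligned points is $\lesssim L\delta+(\lambda\delta)^{1/2}$.
\end{lemma}

\begin{proof}
Put $q_*:=(\lambda\delta)^{1/2}$, so that $q_*\delta\leq1$. Fix $(q,p)$ and let $g(x):=qf(x)-px$. Then $g''\simeq q/\lambda$.

Suppose that $(x_0,y_0)$ is aligned in this direction, and let $r:=qy_0-px_0\in\Z$. On $[x_0,x_0+q]$ we have $|g-r|\leq q\delta$. Taking a second difference gives $q\lesssim q_*$. By the mean value theorem, $|g'|\leq2\delta+C_0q^2/\lambda\leq C_1\delta$ on this interval. For a given $r$, these intervals have disjoint interiors. So the number of points aligned in this direction is at most
\begin{equation}\label{onedir}
\frac1q\sum_{r\in\Z}\big|\{x\in I':|g(x)-r|\leq q\delta\}\big|,\qquad I':=\{x\in I:|g'(x)|\leq C_1\delta\}.
\end{equation}

Let $g_0$ be the minimum of $g$ on the interval $I'$. By strong convexity, $g'^2\gtrsim(q/\lambda)(g-g_0)$ on $I'$. The image of the Lebesgue measure of $I'$ under $g-g_0$ therefore has density $\lesssim(\lambda/q)^{1/2}w^{-1/2}$, and is supported in $0\leq w\lesssim\lambda\delta^2/q$. Since $q\delta\lesssim1$, the sum in \eqref{onedir} is
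\[
\lesssim(\lambda/q)^{\frac12}\left((q\delta)^{\frac12}+q\delta\,(\lambda\delta^2/q)^{\frac12}\right)=q_*+q_*^2\delta\leq2q_* .
\]
Thus each direction accounts for $O(q_*/q)$ points.

The slope $p/q$ lies within $C_1\delta/q$ of $f'(I)$, an interval of length $O(L/\lambda)$. Distinct fractions with denominators in $[q_1,2q_1)$ are at least $(2q_1)^{-2}$ apart, so $O(1+q_1^2L/\lambda)$ of them occur. Summing over dyadic $q_1\lesssim q_*$ gives $O(q_*+q_*^2L/\lambda)$.
\end{proof}

\subsection{Points near a parabola}

\begin{proposition}\label{parabola}
Fix $C\geq1$ and $\eps>0$. Let $(x,y)\mapsto(X,Y)$ be a real affine map whose linear part has determinant $1$ and norm at most $C$. Let $R\geq2$ and $R^{-1}\leq\delta\leq R^{-1/3}$. Let $S$ be a set of points $(x,y)\in\Z^2$, no three of them collinear, such that
\[|X|\leq R^{1/2},\qquad|Y-X^2/R|\leq\delta .\]
Then $\#S\lesssim R^{4\eps}(R\delta)^{1/4}$.
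\end{proposition}

We may assume that $\eps<1/3$ and that $R$ is large. After cutting the strip into $O(R^{2\eps})$ parallel strips and translating $Y$, it is enough to prove $\#S\lesssim R^{2\eps}(R\delta)^{1/4}$ when $\delta\leq R^{-1/3-2\eps}$. We put
\[\ell_*:=(R/\delta)^{1/4}\leq R^{1/2},\qquad D:=\lceil2/\eps\rceil .\]
Then $\frac12R^{-\eps}\ell_*\geq(R\delta)^{1/2}$. All polynomials below have degree bounded in terms of $\eps$, and the implicit constants may depend on these degrees.

\subsubsection{The lattice of integer polynomials}

Let $J=[c-\ell,c+\ell]$ be a subinterval of $J_0:=[-R^{1/2},R^{1/2}]$ with $\ell\geq(R\delta)^{1/2}$. The coordinates
\[\xi:=\frac{X-c}{\ell},\qquad\eta:=\frac{Y-X^2/R}{\delta}\]
identify the strip $T_J:=\{X\in J,\ |Y-X^2/R|\leq\delta\}$ with the square $[-1,1]^2$.

Let $E_m$ be the space of real polynomials in $(x,y)$ of degree at most $m$, and let $\Lambda_m$ be the lattice of those with integer coefficients. We give $E_m$ the Euclidean norm of $L^2([-1,1]^2,d\xi\,d\eta)$, and we call $d_m(J)$ the covolume of $\Lambda_m$. Elements of $E_m$ are polynomials of degree at most $2m$ in $(\xi,\eta)$. So their Euclidean norm is comparable to $\|F\|_J:=\sup_{T_J}|F|$. For the same reason, by compactness,
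\begin{equation}\label{mult}
\|FG\|_J\simeq\|F\|_J\|G\|_J .
\end{equation}

\begin{lemma}\label{covol}
\begin{enumerate}
\item[(i)] We have $d_0(J)\simeq1$, and $d_m(J)/d_{m-1}(J)\lesssim R^m(\ell/\ell_*)^{m^2}$ for $m\geq1$.
\item[(ii)] Every nonzero $F\in\Lambda_D$ satisfies $\|F\|_{J_0}\gtrsim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X_1:=X-c$, $Y_1:=Y-c^2/R-2cX_1/R$ and $W:=X_1^2-RY_1$. Consider the polynomials
\[B_{\alpha\beta\gamma}:=X_1^\alpha Y_1^\beta W^\gamma,\qquad\alpha\in\{0,1\},\quad\alpha+\beta+2\gamma\leq m .\]
The part of highest degree of $B_{\alpha\beta\gamma}$ is $X_1^{\alpha+2\gamma}Y_1^\beta$. Hence these polynomials form a basis of $E_m$ which is unitriangular with respect to the monomials in $(X_1,Y_1)$. The affine map $(x,y)\mapsto(X_1,Y_1)$ has determinant $1$, so it acts on $E_m$ with determinant $1$. Therefore $d_m(J)$ is the volume of the parallelepiped spanned by the $B_{\alpha\beta\gamma}$.

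With $\sigma:=R\delta/\ell^2\in(0,1]$, we have
\begin{equation}\label{basis}
B_{\alpha\beta\gamma}=\ell^\alpha(\ell^2/R)^\beta(-R\delta)^\gamma\cdot\xi^\alpha(\xi^2+\sigma\eta)^\beta\eta^\gamma .
\end{equation}
The functions $\xi^\alpha(\xi^2+\sigma\eta)^\beta\eta^\gamma$ are linearly independent for each $\sigma\in[0,1]$, because their terms of highest degree in $\xi$ are the distinct monomials $\xi^{\alpha+2\beta}\eta^\gamma$. By compactness, their Gram matrix and its inverse are bounded uniformly in $\sigma$. It follows that
\[
\frac{d_m(J)}{d_{m-1}(J)}\simeq\prod_{\alpha+\beta+2\gamma=m}\ell^\alpha(\ell^2/R)^\beta(R\delta)^\gamma .
\]
In this product $\sum\alpha\leq m$, $\sum\beta\geq m^2/2$ and $\sum\gamma\leq m^2/4$. As $1\leq R\delta\leq\ell^2\leq R$, the product is at most $R^m(\ell^4\delta/R)^{m^2/4}$. This is (i).

For (ii), take $c=0$ and $\ell=R^{1/2}$. The scalar factors in \eqref{basis} then have modulus at least $1$. So the coordinates of $F$ in the basis $(B_{\alpha\beta\gamma})$ are $O(\|F\|_{J_0})$. Those with $\alpha+\beta+2\gamma=\deg F$ are the coefficients, in the variables $(X,Y)$, of the part of highest degree of $F$. In the variables $(x,y)$ this part is a nonzero integer form. Since the linear change of variables is bounded, one of these coordinates is $\gtrsim1$.
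\end{proof}

We call $J$ \emph{algebraic} if $\|F\|_J<1$ for some nonconstant $F\in\Lambda_D$ which is irreducible in $\Z[x,y]$. Such an $F$ vanishes on $T_J\cap\Z^2$.

\begin{lemma}\label{exist}
If $\ell\leq R^{-\eps}\ell_*$, then $J$ is algebraic.
\end{lemma}

\begin{proof}
Our choice of $D$ gives $\sum_{m=1}^D(m-\eps m^2)\leq-1$. Hence $d_D(J)\lesssim R^{-1}$ by Lemma \ref{covol}. Minkowski's theorem provides a nonzero $F\in\Lambda_D$ with $\|F\|_J\lesssim R^{-1/\dim E_D}$. For large $R$ it is not constant, and by \eqref{mult} one of its nonconstant irreducible factors has norm less than $1$.
\end{proof}

\subsubsection{Curves whose equation is not small}

We use the Yomdin--Gromov lemma in the following form, see \cite{Bur}. For all $m$ and $r$, the zero set in $[-1,1]^2$ of a nonzero real polynomial of degree at most $m$ is covered by the images of $O_{m,r}(1)$ maps $(0,1)\to[-1,1]^2$ of class $C^r$, whose derivatives up to order $r$ are bounded by $1$.

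\begin{lemma}\label{curve}
Let $F$ be irreducible in $\Z[x,y]$, of degree $e$ with $2\leq e\leq D$, and assume that $\|F\|_J\gtrsim1$. Then $F$ has $O(R^\eps(1+\ell/\ell_*))$ zeros in $T_J\cap\Z^2$.
\end{lemma}

\begin{proof}
Put $B:=\max(1,\ell/\ell_*)\leq R$, and let $m>D$ be an integer which will depend only on $\eps$. By Gauss's lemma, $\Lambda_m\cap FE_{m-e}=F\Lambda_{m-e}$. So $\overline\Lambda:=\Lambda_m/F\Lambda_{m-e}$ is a lattice in the Euclidean space $E_m/FE_{m-e}$. Its rank is
\[r=\sum_{j=m-e+1}^m(j+1)\geq e(m-D)+1 .\]
By \eqref{mult} and the assumption on $F$, the covolume of $F\Lambda_{m-e}$ is $\gtrsim d_{m-e}(J)$. Lemma \ref{covol} then gives
\begin{equation}\label{quot}
\operatorname{covol}\overline\Lambda\lesssim\frac{d_m(J)}{d_{m-e}(J)}\lesssim\big(B^{m^2}R^m\big)^e .
\end{equation}

Let $H_1,\dots,H_r\in\Lambda_m$ represent a basis of $\overline\Lambda$. Let $G_1,\dots,G_r$ be an orthonormal basis of the orthogonal complement of $FE_{m-e}$ in $E_m$. Evaluation at a zero of $F$ is a linear form on the quotient. So for any zeros $P_1,\dots,P_r$ of $F$,
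\begin{equation}\label{dets}
|\det(H_i(P_j))|=\operatorname{covol}\overline\Lambda\cdot|\det(G_i(P_j))| .
\end{equation}

Apply the Yomdin--Gromov lemma to $F$ in the coordinates $(\xi,\eta)$, and let $\psi$ be one of the resulting maps. The functions $G_i\circ\psi$ are bounded in $C^r$. Suppose that $P_j=\psi(t_j)$, with all $t_j$ in an interval of length $\rho$. Taking divided differences of the columns gives
\[|\det(G_i(P_j))|\lesssim\prod_{i<j}|t_i-t_j|\leq\rho^{r(r-1)/2}.\]
Choose
\[\rho:=c_1\big(B^{m^2}R^m\big)^{-1/(m-D)^2},\]
with $c_1>0$ a small constant. Since $e\geq2$, we have $r(r-1)/2\geq e(m-D)^2$. By \eqref{quot}, the quantity \eqref{dets} is then less than $1$. If the $P_j$ are lattice points it is an integer, so it vanishes.

Consequently the integer vectors $(H_i(P))_{i\leq r}$, where $P$ runs over the integer zeros of $F$ on one such arc, do not span $\mathbb Q^r$. Some nontrivial rational combination $H$ of the $H_i$ vanishes at all these points. It is not divisible by $F$, hence it is coprime to $F$. By B\'ezout's theorem the arc carries at most $em$ integer zeros of $F$.

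There are $O(1/\rho)$ arcs. Since $B\leq R$, we have $1/\rho\lesssim BR^\eps$ once $m$ is large enough in terms of $\eps$.
\end{proof}

\subsubsection{Proof of Proposition \ref{parabola}}

Bisect $J_0$ repeatedly, and stop at the first generation with $\ell\leq R^{-\eps}\ell_*$. All the intervals obtained satisfy $\ell\geq\frac12R^{-\eps}\ell_*\geq(R\delta)^{1/2}$. Those of the last generation are algebraic, by Lemma \ref{exist}. So the maximal algebraic intervals of this family cover $J_0$, and they have disjoint interiors.

Let $J$ be one of them, with polynomial $F$. If $F$ has degree $1$, then $\#(S\cap T_J)\leq2$. Otherwise let $J'$ be the parent of $J$, or $J'=J_0$ if $J=J_0$. Then $\|F\|_{J'}\gtrsim1$, by maximality in the first case and by Lemma \ref{covol}(ii) in the second. So Lemma \ref{curve} applies on $J'$. In all cases
\[\#(S\cap T_J)\lesssim R^\eps(1+|J|/\ell_*)\lesssim R^{2\eps}|J|/\ell_* .\]
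Summing over $J$ gives $\#S\lesssim R^{2\eps}R^{1/2}/\ell_*=R^{2\eps}(R\delta)^{1/4}$. \qed

\subsection{Proof of Theorem \ref{lattice}}

Since $\delta\leq(\delta/\lambda)^{1/4}$, Lemma \ref{aligned} takes care of the aligned points. Cut $I$ into $O(1+L\lambda^{-1/2})$ intervals of length at most $c\lambda^{1/2}$, where $c$ is a small constant. Fix one of them, and a point $x_0$ in it. After an integer shear of the plane, $|f'(x_0)|\leq1$. Put
\[R:=2/f''(x_0)\simeq\lambda,\qquad\beta:=f'''(x_0)/6=O(\lambda^{-2}),\]
\[t:=x-x_0,\qquad Y:=y-f(x_0)-f'(x_0)t,\qquad X:=t+\tfrac12\beta R^2Y .\]
The map $(x,y)\mapsto(X,Y)$ has determinant $1$ and bounded linear part.

Consider a point of $T$ above our interval. As $\delta\geq1/\lambda$, Taylor's formula gives $Y=t^2/R+\beta t^3+O(\delta)=O(1)$. Hence $|X|\leq R^{1/2}$. Moreover $\beta Rt$ and $\beta t^3$ are $O(\lambda^{-1/2})$, so
\[\frac{X^2}R=\frac{t^2}R+\beta Rt\,Y+O(\lambda^{-1})=\frac{t^2}R+\beta t^3+O(\delta)=Y+O(\delta).\]
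Thus this part of $T$ is covered by $O(1)$ strips to which Proposition \ref{parabola} applies. It contains $O(\lambda^{4\eps}(\lambda\delta)^{1/4})$ nonaligned points. We sum over the intervals and rename $\eps$. \qed

\medskip
The theorem will be used in the following form.

\begin{corollary}\label{cor}
Assume \eqref{hyp} and $|I|\leq C_0\lambda$. Let $0\leq\delta\leq C_0\lambda^{-1/3}$ and $m\geq1$. For every interval $J$ with $|J|\geq1$,
\[\#\{n\in I\cap J\cap\Z:\ \dist(f(n),\Z)\leq m(\delta+\lambda^{-1})\}\lesssim m\,\lambda^\eps(1+\lambda\delta)^{\frac14}|J|^{\frac12}.\]
\end{corollary}

\begin{proof}
Cover the strip by $O(m)$ strips of half-width $\delta':=\min(\delta+\lambda^{-1},\lambda^{-1/3})$ around translates of the graph. With $L:=\min(|J|,C_0\lambda)$, each of them contains $O(L)$ lattice points above $I\cap J$. Together with Theorem \ref{lattice}, this gives the bound
\[\lambda^\eps\left(L(\delta'/\lambda)^{\frac14}+\min\big(L,(\lambda\delta')^{\frac12}\big)\right)\lesssim\lambda^\eps(\lambda\delta')^{\frac14}L^{\frac12}.\qedhere\]
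\end{proof}

\section{Twist spheres of revolution}

\subsection{First results}

The first two paragraphs apply to spheres, to tori and to the disk.

\subsubsection{A uniform WKB estimate for joint eigenfunctions}

Let $t$ be the conformal coordinate, $dt=ds/a$, and put $b(t):=a^2$. There is an orthonormal eigenbasis made of the functions $\phi_{k,n}=u_{k,n}(t)e^{in\theta}$, $k,n\geq0$, and of their conjugates for $n\geq1$. The function $u=u_{k,n}$ is real. Writing $\nu=\lambda_{k,n}$ for the frequency, it solves
\begin{equation}\label{ode}
u''+\nu^2(b(t)-\mu^2)u=0,\qquad\mu:=n/\nu .
\end{equation}
We have $\mu\leq A$, since
\begin{equation}\label{dirichlet}
\nu^2=\int_M|\nabla\phi_{k,n}|^2\geq n^2\int_Ma^{-2}|\phi_{k,n}|^2 .
\end{equation}

The next lemma makes no assumption on the turning points.

\begin{lemma}\label{wkb}
Assume that $|V|,|V'|,|V''|\leq1$ on $[-1,1]$, and let $\nu\geq1$. Every real solution of $u''+\nu^2Vu=0$ satisfies
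\[u(0)^2\lesssim(|V(0)|+\nu^{-1})^{-\frac12}\int_{-1}^1u^2 .\]
\end{lemma}

\begin{proof}
Let $\tau:=\max(|V(0)|^{1/2},|V'(0)|/10,\nu^{-1/2})\leq1$. Replace $u(t)$, $V(t)$ and $\nu$ by $u(\tau t)$, $\tau^{-2}V(\tau t)$ and $\nu\tau^2$. The inequality for the new data implies the one we want. Now $|V(0)|\leq1$, $|V'(0)|\leq10$ and $\nu\geq1$, with equality in at least one of the three, and $|V''|\leq1$. Normalize $\int_{-1}^1u^2=1$ and put $Q:=\nu^2V$.

On an interval of length $r$ where $|Q|\lesssim r^{-2}$, the equation and the Sobolev inequality give
\begin{equation}\label{sob}
\sup\,(u^2+r^2u'^2)\lesssim r^{-1}\int u^2 .
\end{equation}
This settles the case of bounded $\nu$, so let $\nu$ be large. We use the amplitude $\varrho$ and the variation $\mathcal V$ of Appendix \ref{app:wkb}.

Suppose that $|V(0)|=1$, so that $|V|\geq1/2$ for $|t|\leq1/25$. If $V<0$ there, then $u^2$ is convex and $u(0)^2\lesssim1$. If $V>0$, apply \eqref{sob} on a subinterval of length $1/\nu$ on which $\int u^2\lesssim1/\nu$. This gives $\varrho^2\lesssim\nu$ at one point. As $\mathcal V\lesssim1$, the same bound holds at $0$, and again $u(0)^2\lesssim1$.

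In the remaining case we may assume that $V'(0)=10$. Then $9\leq V'\leq11$, and $V$ vanishes at a point $t_0$ with $|t_0|\leq1/9$. Put $r:=\nu^{-2/3}$. As before, $\varrho^2\lesssim\nu$ at some point of $[1/2,1]$. On $[t_0+r,1]$ we have $\mathcal V\lesssim\nu^{-1}r^{-3/2}=1$. Hence $u^2\lesssim|t-t_0|^{-1/2}$ on this interval, and $u^2+r^2u'^2\lesssim r^{-1/2}$ at $t_0+r$. Gronwall's lemma extends the last bound to $[t_0-r,t_0+r]$.

For $t\leq t_0-r$, the function $w:=|t-t_0|^{-1/4}$ satisfies $w''\leq|Q|w$, while $u''=|Q|u$. We have $|u|\lesssim w$ at $t_0-r$ and at some point of $[-1,-1/2]$. By the maximum principle, $|u|\lesssim w$ in between. Altogether $u(0)^2\lesssim(|t_0|+r)^{-1/2}$. We conclude because $|t_0|\simeq|V(0)|$ and $r\geq1/\nu$.
\end{proof}

We apply the lemma to \eqref{ode}, after a fixed rescaling, on a neighborhood of $K$ where $a\simeq1$. For $x\in K$ and $\lambda_{k,n}$ large, we obtain
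\begin{equation}\label{weight}
|\phi_{k,n}(x)|^2\lesssim\lambda_{k,n}^{\frac12}\big(1+|n-\lambda_{k,n}a(x)|\big)^{-\frac12}.
\end{equation}

\subsubsection{Reduction to a counting estimate}

Let $Z_{\lambda,\delta}:=\{(k,n):|\lambda_{k,n}-\lambda|\leq\delta\}$.

\begin{proposition}\label{reduction}
Assume that for each $\eps>0$, for large $\lambda$, for $\lambda^{-1}\leq\delta\leq\lambda^{-1/3}$ and for all intervals $J$ with $|J|\geq1$,
\begin{equation}\label{count}
\#\{(k,n)\in Z_{\lambda,\delta}:n\in J\}\lesssim\lambda^\eps(\lambda\delta)^{\frac14}|J|^{\frac12}.
\end{equation}
Then \eqref{upper} holds.
\end{proposition}

\begin{proof}
We may assume that $\lambda$ is large. Let first $\lambda^{-1}\leq\delta\leq\lambda^{-1/3}$ and $x\in K$. Group the terms of \eqref{diag} according to the dyadic size $L\lesssim\lambda$ of $1+|n-\lambda a(x)|$. By \eqref{weight} and \eqref{count}, each group contributes
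\[\lesssim\lambda^{\frac12}L^{-\frac12}\cdot\lambda^\eps(\lambda\delta)^{\frac14}L^{\frac12}=\lambda^{\frac34+\eps}\delta^{\frac14}.\]
There are $O(\log\lambda)$ groups, which proves \eqref{upper} in this range. For $\delta<\lambda^{-1}$, use that \eqref{diag} is nondecreasing in $\delta$. For $\delta>\lambda^{-1/3}$, cover the frequency interval by $O(\delta\lambda^{1/3})$ intervals of length $\lambda^{-1/3}$. Each contributes $O(\lambda^{2/3+\eps})$ to \eqref{diag}.
\end{proof}

\subsubsection{The joint spectrum}

We now assume that $M$ is a twist sphere. The following result is due to Colin de Verdi\`ere \cite[Section 6]{CdV80}, see also \cite[Sections 1.2 and 2]{Cha25}. Our index $k+n$ is the first index of these references.

\begin{proposition}\label{cdv}
There is a smooth positive function $G$, homogeneous of degree $1$ on a neighborhood of $[0,\infty)^2\setminus\{0\}$, with $\partial_1G>0$ and $G(h(\mu),\mu)=1$ for $0\leq\mu\leq A$, such that
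\[\lambda_{k,n}^2=G(k+\tfrac12,n)^2+O(1),\qquad k,n\geq0 .\]
\end{proposition}

The remainder is $O(1)$ because the subprincipal symbol of $\Delta$ vanishes. It follows that $h$ is smooth on $[0,A]$ and that, for large $\nu=\lambda_{k,n}$,
\begin{equation}\label{bs}
\nu\,h(n/\nu)=k+\tfrac12+O(1/\nu).
\end{equation}
We extend $h$ smoothly a little beyond $A$, keeping $h''\neq0$. Replacing $a$ by its Taylor polynomial of degree $2$ at $s_0$ in \eqref{action} shows that
\begin{equation}\label{end}
h(A)=0,\qquad h'(A)=-\omega .
\end{equation}

\subsection{Proof of Theorem \ref{main} for spheres}

By the twist condition, $f(x):=\lambda h(x/\lambda)-\frac12$ satisfies \eqref{hyp} on $[0,A(\lambda+1)]$. If $(k,n)\in Z_{\lambda,\delta}$, then \eqref{bs} gives $|f(n)-k|\lesssim\delta+\lambda^{-1}$. For $\delta\leq\lambda^{-1/3}$ and large $\lambda$, the integer $n$ therefore determines $k$. Corollary \ref{cor} yields \eqref{count}, and Proposition \ref{reduction} concludes the proof. \qed

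\begin{remark}
On twist spheres the factor $\lambda^\eps$ is not needed for $\delta\geq\lambda^{-1/3}$, which gives the upper bound conjectured in \cite{CCdV}. Indeed, let $\delta=\lambda^{-1/3}$. Above an interval of length $\lambda^{1/3}$, the strip $T$ is covered by $O(1)$ convex sets of area less than $1/2$, and each contains at most two nonaligned points. With Lemma \ref{aligned}, the left side of \eqref{count} is $\lesssim|J|\lambda^{-1/3}+\min(|J|,\lambda^{1/3})$. The dyadic sum in the proof of Proposition \ref{reduction} is then $O(\lambda^{2/3})$.
\end{remark}

\subsection{Proof of Theorem \ref{sharp} for spheres}\label{sec:lower}

Only the lower bounds remain. By the local Weyl law \cite{Hor}, the sum of $|\phi_j(x)|^2$ over $\Lambda\leq\lambda_j\leq2\Lambda$ is $\simeq\Lambda^2$. We can cover $[\Lambda,2\Lambda]$ by $O(\Lambda^{1+\kappa})$ intervals $[\lambda-\lambda^{-\kappa},\lambda+\lambda^{-\kappa}]$. So the left side of \eqref{exponent} is at least $(1-\kappa)/2$.

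For the other two terms, we use \eqref{bs} only when $n$ is large and $k/n$ is small. The function $x\mapsto xh(1/x)$ is increasing on $[1/A,\infty)$. By \eqref{end}, it vanishes at $1/A$ with derivative $A\omega$. Inverting it in \eqref{bs} gives
\begin{equation}\label{beam}
A\lambda_{k,n}=n+\frac{k+1/2}{\omega}+O\left(\frac{(k+1)^2}n\right).
\end{equation}
Together with \eqref{dirichlet}, this implies
\[\int_M(a^{-2}-A^{-2})|\phi_{k,n}|^2\lesssim\frac{k+1}n .\]
The function $a^{-2}-A^{-2}$ is bounded below by a multiple of the squared distance to the equator. Hence half of the mass of $\phi_{k,n}$ lies in a band of width $O(((k+1)/n)^{1/2})$ around the equator. Note that $|\phi_{k,n}|$ is invariant under rotations, and that all parallels close to the equator meet $K$. Taking $k=0$, we find $\|\phi_{0,n}\|_{L^\infty(K)}\gtrsim n^{1/4}\simeq\lambda_{0,n}^{1/4}$. This proves the statements for arbitrary $\omega$.

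Now let $N$ be a large integer, and let $p,q\geq1$ be integers with $|\omega-p/q|\leq1/N$. Put $\lambda:=\lambda_{0,N}\simeq N$ and let $\lambda^{-1}\leq\delta\leq1$. Consider the pairs
\[(k,n)=(jp,N-jq),\qquad0\leq j\leq c(\lambda\delta)^{1/2}/q .\]
By \eqref{beam}, they satisfy $|\lambda_{k,n}-\lambda|\lesssim j^2q^2/\lambda$. So they belong to $Z_{\lambda,\delta}$ if $c$ is a small constant. There are at least $c(\lambda\delta)^{1/2}/q$ of them, and each of the corresponding eigenfunctions has half of its mass in the same band of width $O((\delta/\lambda)^{1/4})$. Averaging the sum in \eqref{diag} over this band, we get
\[\|P_{\lambda,\delta}\|^2_{L^2(M)\to L^\infty(K)}\gtrsim q^{-1}\lambda^{\frac34}\delta^{\frac14}.\]
If $\omega$ is rational, we keep $q$ fixed and let $N\to\infty$. If $\omega$ is a Liouville number, we can let $N\to\infty$ along a sequence for which $q=N^{o(1)}$. In both cases the left side of \eqref{exponent} is at least $(3-\kappa)/8$ for $0\leq\kappa\leq1$. \qed

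\section{The case of twist tori}

Here \eqref{ode} is a periodic problem, and for each $n$ we number the $\lambda_{k,n}$ in increasing order. Let $t_1$ be the point where $b=A_0^2$.

\subsection{The action and the joint spectrum}

We have $\pi h(\mu)=\int(b-\mu^2)_+^{1/2}dt$, so $h''<0$ on $[0,A_0)$. On each side of the critical value $A_0$, the action has the classical form
\[h(\mu)=h_1(\mu)(\mu-A_0)\log|\mu-A_0|+h_2(\mu),\]
with $h_1,h_2$ smooth up to $A_0$ and $h_1(A_0)\neq0$, see \cite{CdVP}. As before, \eqref{end} holds and we extend $h$ a little beyond $A$. With $\sigma:=|\mu-A_0|$, the twist condition gives, for all $\mu\neq A_0$,
\begin{equation}\label{hder}
|h'|\lesssim\log(2+1/\sigma),\qquad|h''|\simeq\sigma^{-1},\qquad|h'''|\lesssim\sigma^{-2},\qquad|h^{(4)}|\lesssim\sigma^{-3}.
\end{equation}

\begin{proposition}\label{torus}
Let $\nu=\lambda_{k,n}$ be large, $\mu=n/\nu$ and $N:=|n-\nu A_0|=\nu\sigma$.
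\begin{enumerate}
\item[(i)] We have $k=\nu h(\mu)+O(\log\nu)$.
\item[(ii)] If $\mu\geq(A_0+A)/2$, then \eqref{bs} holds.
\item[(iii)] If $N$ is larger than some constant, then $\dist(2\nu h(\mu),\Z)\lesssim1/N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $Q:=\nu^2(b-\mu^2)$.

(i) By Sturm--Liouville theory, $u$ has $k$ or $k+1$ zeros. By Sturm comparison, $O(1)$ of them lie in the arc $\{Q<1\}$. On $\{Q\geq1\}$, the angle defined by $\tan\vartheta=Q^{1/2}u/u'$ satisfies $\vartheta'=Q^{1/2}+\frac{Q'}{4Q}\sin2\vartheta$. Since $Q$ has two intervals of monotonicity, the integral of $|Q'|/Q$ over this set is $O(\log\nu)$. So the number of zeros is $\frac1\pi\int Q_+^{1/2}+O(\log\nu)$.

(ii) By the min-max principle, $-\mu^2$ is the eigenvalue of index $k$ of $-\hbar^2\partial_t^2-b$, where $\hbar=1/\nu$. We use the Bohr--Sommerfeld rule for a nondegenerate well \cite{HR,CdV05}: the eigenvalue $E$ of index $k$ satisfies
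\[\frac1{\pi\hbar}\int(E+b)_+^{1/2}dt=k+\tfrac12+O(\hbar),\]
uniformly from the bottom of the well up to any fixed level below the next critical value. This is \eqref{bs}.

(iii) By (ii), we may assume that $\mu\leq(A_0+A)/2$. We use the phase $\varphi$ and the amplitude $\varrho$ of Appendix \ref{app:wkb}. Note that $|Q'|\lesssim\nu^2|t-t_1|$ and $|Q''|\lesssim\nu^2$. So on any arc where
\begin{equation}\label{good}
Q\simeq\nu^2(\sigma+|t-t_1|^2),
\end{equation}
we have $\mathcal V\lesssim\nu^{-1}\int(\sigma+|t-t_1|^2)^{-3/2}dt\lesssim1/N$.

If $\mu<A_0$, then \eqref{good} holds on the whole circle. The phase $\varphi$ increases by a multiple of $2\pi$ in one period. Hence $\pi\nu h(\mu)=\int Q^{1/2}\in2\pi\Z+O(1/N)$.

Let $\mu>A_0$. In the variable $x:=(t-t_1)/\sqrt\sigma$, the equation reads $u_{xx}+N^2Vu=0$, where $V:=(b-\mu^2)/\sigma$ is bounded in $C^\infty$ on compact sets. The function $V$ is negative on an interval $(x_-,x_+)$ with $|x_\pm|\simeq1$, and $|V'(x_\pm)|\simeq1$. Fix a small $\gamma>0$. Then \eqref{good} holds, with constants depending on $\gamma$, on the complement $\Gamma$ of $(x_--\gamma,x_++\gamma)$ in the circle. We claim that
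\begin{equation}\label{signs}
uu_x\leq0\ \text{ at }x_-+\gamma,\qquad uu_x\geq0\ \text{ at }x_+-\gamma .
\end{equation}

Put $E:=u^2+N^{-2}u_x^2$, so that $|E_x|\leq CNE$ near $[x_-,x_+]$. On $[x_-,x_+]$ we have
\[E_x=2(1+|V|)uu_x,\qquad(uu_x)_x=u_x^2+N^2|V|u^2 .\]
Suppose that $uu_x>0$ at $x_-+\gamma$. Then $E$ increases on $[x_-+\gamma,x_+]$. On the middle third of $[x_-,x_+]$ we have $(uu_x)_x\gtrsim N^2E$, so $E$ grows there by a factor at least $\frac12e^{cN}$. The constants $c$ and $C$ do not depend on $\gamma$, and
\[E(x_++\gamma)\geq\tfrac12e^{(c-3C\gamma)N}E(x_--\gamma).\]
But these two values of $E$ are comparable, because $\varrho$ is almost constant on $\Gamma$. This is a contradiction for small $\gamma$ and large $N$. The second inequality in \eqref{signs} is symmetric.

By \eqref{signs}, the connection formula \eqref{connect} applies at both turning points, after a fixed rescaling, and after a reflection in the case of $x_-$. Along $\Gamma$, the variation of $\varphi$ is $\int_\Gamma Q^{1/2}+O(1/N)$. Adding the three contributions gives $\int Q_+^{1/2}dt+\pi/2\in\pi\Z+O(1/N)$, which proves (iii).
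\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{sharp} for tori}

We check \eqref{count}. If $|\nu-\lambda|\leq1$, then $\nu h(n/\nu)=\lambda h(n/\lambda)+O(\log\lambda)$ by \eqref{hder}. So by Proposition \ref{torus}(i), each $n$ occurs $O(\log\lambda)$ times in $Z_{\lambda,\delta}$. It is thus enough to count values of $n$, and we may discard those for which $|n-\lambda A_0|$ is bounded.

The other values lie in $O(\log\lambda)$ intervals $I$ on which $N\leq|x-\lambda A_0|\leq2N$, with $N$ large and $N\lesssim\lambda$. By \eqref{hder}, the function $f(x):=2\lambda h(x/\lambda)$ satisfies \eqref{hyp} on $I$, \emph{with $N$ in place of $\lambda$}. For $(k,n)\in Z_{\lambda,\delta}$ and $n\in I$, Proposition \ref{torus}(iii) and \eqref{hder} give
\[\dist(f(n),\Z)\lesssim\delta\log\lambda+N^{-1}.\]
Since $\delta\lesssim N^{-1/3}$, Corollary \ref{cor} applies with $m\simeq\log\lambda$. The number of such $n$ in $J$ is $\lesssim N^\eps(1+N\delta)^{1/4}|J|^{1/2}\log\lambda$. Summing over $I$ and renaming $\eps$ proves \eqref{count}, hence Theorem \ref{main}.

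If $n$ is large and $k/n$ is small, then $h(\mu)$ is small by Proposition \ref{torus}(i). So $\mu$ is close to $A$, and \eqref{bs} holds. Section \ref{sec:lower} therefore applies without change and proves Theorem \ref{sharp}. \qed

\section{The case of the Euclidean disk}

Here $a(s)=s$ on $[0,1]$, the $\lambda_{k,n}$ are the positive zeros of the Bessel function $J_n$, and
\[\pi h(\mu)=\sqrt{1-\mu^2}-\mu\arccos\mu,\qquad\pi h''(\mu)=(1-\mu^2)^{-1/2}.\]
Choose $c>0$ such that $s\leq1-3c$ on $K$.

If $\mu\geq1-c$, then \eqref{ode} gives $(u^2)''\gtrsim\nu^2u^2$ for $s\leq1-2c$. Comparison with a hyperbolic cosine shows that $u$ is exponentially small on $K$. These eigenfunctions can be left out of \eqref{diag} and of $Z_{\lambda,\delta}$.

For $0\leq n\leq(1-c)\nu$, the stationary phase method in Bessel's integral gives, uniformly,
\[J_n(\nu)=\sqrt{2/\pi}\,(\nu^2-n^2)^{-\frac14}\Big(\cos\big(\pi\nu h(n/\nu)-\tfrac\pi4\big)+O(1/\nu)\Big).\]
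The remaining pairs $(k,n)\in Z_{\lambda,\delta}$ thus satisfy $\dist(f(n),\Z)\lesssim\delta+\lambda^{-1}$, where $f(x):=\lambda h(x/\lambda)+\frac14$. This function satisfies \eqref{hyp} on $[0,(1-c/2)\lambda]$. Consecutive zeros of $J_n$ are more than $3$ apart, so $n$ determines $k$. Corollary \ref{cor} gives \eqref{count} for these pairs, and Theorem \ref{disk} follows as in Proposition \ref{reduction}. \qed

\bigskip
\noindent{\bf\Large Appendices}
\appendix

\section{The WKB approximation}\label{app:wkb}

Let $u\neq0$ be a real solution of $u''+Qu=0$ on an interval where $Q>0$. Put $dz=Q^{1/2}dt$ and $U:=Q^{1/4}u$. Then $U_{zz}+(1+\chi)U=0$, with $\chi:=Q^{-3/4}(Q^{-1/4})''$. Writing $U=\varrho\sin\varphi$ and $U_z=\varrho\cos\varphi$, we get
\[\varphi_z=1+\chi\sin^2\varphi,\qquad(\log\varrho)_z=-\chi\sin\varphi\cos\varphi .\]
So the variations of $\log\varrho$ and of $\varphi-z$ on the interval are $O(\mathcal V)$, where
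\[\mathcal V:=\int\left(|Q''|Q^{-\frac32}+Q'^2Q^{-\frac52}\right)dt .\]
Wherever $|Q'|\lesssim Q^{3/2}$, we have $\varrho^2\simeq Q^{1/2}u^2+Q^{-1/2}u'^2$.

We also need the connection formula at a simple turning point. Let $Q=N^2V$, where $V$ stays in a bounded subset of $C^\infty([-1,1])$, with $V(0)=0$ and $V'\gtrsim1$. If $uu'\geq0$ at $-1$, then
\begin{equation}\label{connect}
\varphi(1)=\int_0^1Q^{1/2}dt+\frac\pi4+O(1/N)\pmod\pi .
\end{equation}
Indeed, by \cite[Chapter 11, Theorem 3.1]{Olv}, there is a basis of solutions approximated, together with their derivatives, by the Airy functions $\mathrm{Ai}$ and $\mathrm{Bi}$, with errors $O(1/N)$ relative to their envelopes. The sign condition forces the coefficient of the second solution to be exponentially smaller than that of the first. Formula \eqref{connect} then comes from the asymptotics of $\mathrm{Ai}$ on the negative axis.

\section{Examples of twist metrics}\label{app:ex}

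Consider the ellipsoid with semi-axes $1,1,c$, and put $m:=c^2-1>-1$. Then $a=\cos\beta$ and $ds=w\,d\beta$, where $w:=(1+ma^2)^{1/2}$. In particular $\omega=c$. The substitution $\sin\beta=\sqrt{1-\mu^2}\sin\alpha$ gives $a^2=\cos^2\alpha+\mu^2\sin^2\alpha$ and
\[-\pi h'(\mu)=\int_{-\pi/2}^{\pi/2}\frac{\mu w}{a^2}\,d\alpha=\pi+m\int_{-\pi/2}^{\pi/2}\frac{\mu}{1+w}\,d\alpha .\]
Moreover
\[\frac{\partial}{\partial\mu}\,\frac\mu{1+w}=\frac{w+1+m\cos^2\alpha}{w(1+w)^2}>0 .\]
So $h''$ does not vanish on $[0,1]$ when $c\neq1$.

Next consider the torus with metric $(c+\cos t)(dt^2+d\theta^2)$, $c>1$. For $A_0<\mu\leq A$ we have $-\pi h'(\mu)=\mu\,\mathcal T(\mu^2-c)$, where $\mathcal T(y):=\int_{\{\cos t>y\}}(\cos t-y)^{-1/2}dt$ is a multiple of the period of the pendulum. On $(-1,1]$, the ratio $\mathcal T'/\mathcal T$ is bounded above by a negative constant. Hence $-\pi h''=\mathcal T+2\mu^2\mathcal T'<0$ for large $c$, and these metrics are twist tori.

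\end{document}
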